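\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\HF}{H^{\rm F}}
\newcommand{\EF}{E^{\rm F}}
\newcommand{\EB}{E^{\rm B}}
\newcommand{\A}{\mathcal A}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\V}{\mathcal V}
\newcommand{\kk}{\mathsf k}
\newcommand{\fa}{\mathfrak a}
\newcommand{\hH}{\widehat H}
\newcommand{\bT}{\boldsymbol\Theta}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{Bogoliubov spectrum and Lee--Huang--Yang correction\\ for a dilute gas of bound fermion pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}
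\maketitle

\begin{abstract}
We study the many-body Schr\"odinger operator of a two-component Fermi gas in which pairs bind and larger clusters do not. In the Gross--Pitaevskii regime, and slightly beyond it, we prove that its low-lying eigenvalues agree with those of a repulsive Bose gas, up to errors much smaller than the energy of one phonon. The scattering length of the bosons is determined by the four-body problem of two pairs. It follows that the ground state energy contains the Lee--Huang--Yang correction and that the excitation spectrum is Bogoliubov's. Our stability hypothesis holds for every bounded, radial, finite-range potential that binds, provided fermions of equal spin repel each other sufficiently.
\end{abstract}

\section{Introduction}

Two fermions of opposite spin that attract each other strongly enough form a molecule. A cold and dilute gas of such molecules is expected to behave as a Bose gas. This is the strong coupling end of the BEC--BCS crossover of Leggett \cite{Leggett} and Nozi\`eres and Schmitt-Rink \cite{NSR}.

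The published mathematical results on this regime that we know of start from a mean-field functional. Hainzl and Seiringer \cite{HS} derived the Gross--Pitaevskii (GP) energy from BCS theory. The dynamics was treated in \cite{HSch}, and bounded domains in \cite{FLS}. Br\"aunlich, Hainzl and Seiringer \cite{BHS}, whose work is our starting point, included the direct and exchange terms. They obtained the GP energy from the Bogolubov--Hartree--Fock (BHF) functional, with an explicit coupling constant $g$. As stressed in \cite{HS}, the underlying problem is to understand pairing from the many-body Hamiltonian itself.

Two predictions in the physics literature go beyond these functionals. According to Petrov, Salomon and Shlyapnikov \cite{PSS}, the coupling is set by the scattering length $a$ of two molecules, which is a four-body quantity. Leyronas and Combescot \cite{LC} argued that the composite nature of the molecules remains invisible at the next order. At pair density $\varrho$ and binding energy $E_b$, the energy per pair should thus be given by the formula of Lee, Huang and Yang \cite{LHY},
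\begin{equation}\label{lhy}
-E_b+2\pi a\varrho\Big(1+\frac{128}{15\sqrt\pi}\sqrt{\varrho a^3}+\dots\Big).
\end{equation}
The correction has been measured in a gas of fermion pairs \cite{Navon}.

For elementary repulsive bosons this order is well understood. The energy in the thermodynamic limit was obtained in \cite{YY,FS,BBCOS}. Boccato, Brennecke, Cenatiempo and Schlein \cite{BBCS} determined the energy and the excitation spectrum in the GP regime. These proofs use the positivity of the interaction, and even small attractive parts require additional arguments at leading order \cite{Lee,Yin}. Molecules have no such positivity. They attract, deform and exchange constituents, and their wave function changes sign.

We prove a comparison theorem that removes this obstacle. Take $N$ pairs on a torus of side $L$, with $N\le L^{1+\epsilon}$, and subtract their binding energy. Then the low-lying eigenvalues $\EF_j$ of the Fermi gas and the eigenvalues $\EB_j$ of $N$ repulsive bosons with scattering length $a$ satisfy
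\[
|\EF_j-\EB_j|\le L^{-1/5}\big(\EB_j-\EB_0+L^{-2}\big).
\]
In the GP regime $N\sim L$, the leading interaction energy is of order $L^{-1}$. The Lee--Huang--Yang term and the phonon energies are of order $L^{-2}$, so the comparison resolves both. Together with \cite{BBCS}, it gives the Bogoliubov spectrum of the Fermi gas, and formula \eqref{lhy} in the form \eqref{lhylim} below.

Our trial states are of the resonating group type \cite{Wheeler}, corrected by the exact scattering solution of two pairs. The lower bound is a Feshbach-type argument, arranged so that all precise estimates concern the bosons, for which positivity is available. We also use Dyson's estimate along rays \cite{Dyson} and the cell method of Lieb and Yngvason \cite{LY}.

\section{Main Results}

Let $\Lambda=(\R/L\mathbb Z)^3$ and $N\ge2$. There are $N$ fermions of spin up at $x_1,\dots,x_N$ and $N$ of spin down at $y_1,\dots,y_N$. On functions that are antisymmetric in each of the two groups we consider
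\[
\HF=\sum_i(-\Delta_{x_i}-\Delta_{y_i})+\sum_{i,j}V(x_i-y_j)+\sum_{i<j}\big(U(x_i-x_j)+U(y_i-y_j)\big)+NE_b .
\]

\begin{assumption}\label{a1}
The potentials $V$ and $U$ are real, bounded, radial and compactly supported. The operator $-2\Delta+V$ on $\R^3$ has a normalized ground state $\alpha>0$ with energy $-E_b<0$.
\end{assumption}

The constant in $\HF$ cancels the binding energy of $N$ separate pairs. The operator $\kk=-2\Delta+V+E_b\ge0$ has a gap above its ground state. The functions $\alpha$, $\nabla\alpha$ and $\Delta\alpha$ are bounded and decay exponentially.

A gas of pairs can be the ground state only if larger molecules and droplets do not form. We require this with a small margin. Let $d$ be the smallest distance between two fermions of equal spin.

\begin{assumption}\label{a2}
There are $c,\nu>0$ such that, for all large $L$ and all $N\ge2$,
\[
\HF\ge c\,(1+d)^{-\nu}-NL^{-4}.
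\]
\end{assumption}

The last term allows for finite size effects. The following proposition shows that the assumption puts no restriction on the binding potential.

\begin{proposition}\label{prop}
For every $V$ as in Assumption~\ref{a1} there is an $R_U$ such that Assumption~\ref{a2} holds whenever $U\ge4\|V\|_\infty\,1_{\{|x|\le R_U\}}$.
\end{proposition}

To define the scattering length, write $x_i=X_i+r_i/2$ and $y_i=X_i-r_i/2$. Let
\[
\A=(N!)^{-1/2}\sum_{\pi}{\rm sgn}(\pi)\,\pi ,
\]
where $\pi$ permutes the $y$ variables. This operator commutes with $\HF$. It maps functions that are symmetric in the pairs $(x_i,y_i)$ to fermionic states.

For two pairs in $\R^3$ we remove the center of mass and put $q=X_1-X_2$. The Hamiltonian becomes
\begin{align*}
K&=-\Delta_q+\kk_1+\kk_2+V_{12},\\
V_{12}&=V(x_1-y_2)+V(x_2-y_1)+U(x_1-x_2)+U(y_1-y_2),
\end{align*}
acting on the antisymmetric functions in $L^2(dq\,dr_1dr_2)$. We set $z=(q,\frac{r_1-r_2}2,\frac{r_1+r_2}2)$. The exchange $y_1\leftrightarrow y_2$ swaps the first two components of $z$. For even $f$ let $J_0f=\A\big(f(q)\alpha(r_1)\alpha(r_2)\big)$, and let $\psi_0=J_01$. Then $K\psi_0$ decays exponentially in $z$, and we define
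\begin{equation}\label{defa}
4\pi a=\inf\big\{\ip{\psi_0+\eta}{K(\psi_0+\eta)}:\ \eta\in C_c^\infty(\R^9)\text{ antisymmetric}\big\}.
\end{equation}

\begin{lemma}\label{scat}
Under Assumptions~\ref{a1} and~\ref{a2}, $a>0$. There is a real antisymmetric solution of $K\varphi_{\rm F}=0$ with the following property. If $\varphi$ is smooth, radial and equal to $1-a/|q|$ for large $q$, then $\xi=\varphi_{\rm F}-J_0\varphi$ satisfies
\[
|\xi|+|\nabla\xi|+|K\xi|\le Ce^{-c|z|}.
\]
\end{lemma}

The proof is in the appendix. Now fix a smooth, radial, compactly supported $v\ge0$ with $v(0)>0$ and scattering length $a$. Such a $v$ exists by scaling. From here on, $\varphi$ is the positive solution of $h\varphi=0$, where $h=-\Delta+v$, that equals $1-a/|q|$ for large $q$. The comparison Hamiltonian is
\[
H=-\frac12\sum_i\Delta_{X_i}+\sum_{i<j}v(X_i-X_j)
\]
on symmetric functions on $\Lambda^N$. Let $\EF_0\le\EF_1\le\dots$ and $\EB_0\le\EB_1\le\dots$ be the eigenvalues of $\HF$ and $H$, counted with multiplicity.

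\begin{theorem}\label{main}
Under Assumptions~\ref{a1} and~\ref{a2} there are $\epsilon,L_0>0$ such that the following holds for $L\ge L_0$ and $2\le N\le L^{1+\epsilon}$. For every $j$ with $\min(\EF_j,\EB_j)\le\EB_0+L^{-1}$,
\begin{equation}\label{comp}
|\EF_j-\EB_j|\le L^{-1/5}\big(\EB_j-\EB_0+L^{-2}\big).
\end{equation}
\end{theorem}

In the next statement, $p$ runs over $2\pi\mathbb Z^3\setminus\{0\}$. The operator
\[
b=L^{-3/2}\iint\alpha(x-y)\,c_\downarrow(y)c_\uparrow(x)\,dx\,dy
\]
annihilates a pair at rest, $c_\uparrow$ and $c_\downarrow$ being the fermionic fields.

\begin{corollary}\label{cor}
Under the same assumptions, let $N\to\infty$ with $\fa=aN/L$ fixed.
\begin{enumerate}
\item[(i)] With the numerical constant $e_\Lambda$ of \cite[Theorem 1.1]{BBCS},
\begin{multline*}
2L^2\EF_0=4\pi\fa(N-1)+e_\Lambda\fa^2\\
-\frac12\sum_p\Big[p^2+8\pi\fa-\sqrt{|p|^4+16\pi\fa p^2}-\frac{(8\pi\fa)^2}{2p^2}\Big]+O(N^{-1/5}).
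\end{multline*}
\item[(ii)] Let $0=\varepsilon_0<\varepsilon_1\le\dots$ list, with multiplicity, the finite sums
\[
\sum_pn_p\sqrt{|p|^4+16\pi\fa p^2},\qquad n_p\in\mathbb N_0 .
\]
Then $2L^2(\EF_j-\EF_0)=\varepsilon_j+O(N^{-1/5})$ for each $j$.
\item[(iii)] For large $N$ the ground state $\Psi$ of $\HF$ is unique. With a suitable phase, it satisfies $\|\Psi-J\Phi_0\|=O(N^{-1/10})$, where $\Phi_0$ is the ground state of $H$ and $J$ is the explicit map \eqref{defJ}. Moreover $\ip{\Psi}{b^*b\Psi}/N\to1$.
\end{enumerate}
\end{corollary}

\begin{remark}
As $\fa\to\infty$, the sum in (i) becomes a Riemann sum for the Lee--Huang--Yang integral. With $\varrho=N/L^3$ we obtain
\begin{equation}\label{lhylim}
\lim_{\fa\to\infty}\ \lim_{N\to\infty}\ \frac1{\sqrt{\varrho a^3}}\Big(\frac{\EF_0}{2\pi a\varrho N}-1\Big)=\frac{128}{15\sqrt\pi}.
\end{equation}
Theorem~\ref{main} also allows $\fa$ to grow as a small power of $N$, which is the regime studied for bosons in \cite{BCaS}.
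\end{remark}

\begin{remark}
Taking $\eta=0$ in \eqref{defa} and using the equation for $\alpha$ gives
\[
2\pi a\le(2\pi)^3\!\int(2p^2+E_b)|\widehat\alpha|^4-\int U\,(\alpha*\alpha)^2+\int(U+V).
\]
For $U=V$, the right side is the constant $g$ of \cite{BHS}. The inequality is strict, because equality would force $K\psi_0=0$ and hence $a=0$. The BHF coupling is therefore the Born approximation to the true one, and it is too large.
\end{remark}

\begin{remark}
We do not treat the thermodynamic limit at fixed density, or external traps. The theorem allows $U=V$, but we do not know whether Assumption~\ref{a2} holds for any of the spin-independent potentials considered in \cite{BHS}.
\end{remark}

{\em Notation}: We put $s=L^\epsilon$, so that $N\le sL$. We write $A\lesssim B$ if $A\le C_\epsilon s^CB$ with $C$ independent of $\epsilon$. A term is \emph{negligible} if it is $O(L^{-m})$ for every $m$, relative to the norms of the functions involved. We fix a smooth function $0\le\theta\le1$ that equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$, and for which $\bar\theta=\sqrt{1-\theta^2}$ is smooth.

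\section{Stability}

We first verify Assumption~\ref{a2} for the potentials in Proposition~\ref{prop}. We then show that the assumption forces states of low energy to consist of pairs.

\begin{proof}[Proof of Proposition~\ref{prop}]
Let $\ell_0$ be a large constant exceeding the range of $V$, and let $R_U=11\ell_0$. Consider two fermions of opposite spin, with relative coordinate $r$ and midpoint $X$. Let $t$ be the distance from $X$ to the nearest other fermion, and put
\[
\ell=\min(t/10,L/20),\qquad m=\max(\ell_0,|r|).
\]
Call the pair \emph{tight} if $\ell\ge m$, and \emph{loose} if $m>\ell\ge m/2$. In both cases its members are each other's unique nearest neighbors, so all these pairs are disjoint. Let $N'$ be $N$ minus the number of tight pairs. There are at most $N'$ loose pairs.

For a fermion $x$, let $n(x)$ count the other fermions of the same spin within distance $R_U$. A pair that interacts through $V$ and is not tight has $t<10\ell_0$, so $n\ge1$ for one of its members. Assign it to a member with the larger $n$. The partners assigned to $x$ lie within $R_U$ of each other, so there are at most $n(x)+1\le2n(x)$ of them. The $V$-interaction of all non-tight pairs is therefore compensated by $U$.

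Next, for $\ell\ge\ell_0$,
\begin{equation}\label{neu}
\int_{|r|\le\ell}\big(2|\nabla f|^2+(V+E_b)|f|^2\big)\ge-Ce^{-c\ell}\int_{|r|\le\ell}|f|^2 .
\end{equation}
Indeed, $\tilde\alpha=\alpha+\eta\sinh(\sqrt{E_b/2}\,|r|)/|r|$ satisfies the Neumann condition at $|r|=\ell$ for some $0<\eta\le Ce^{-c\ell}$, and $\kk\tilde\alpha\ge-C\eta\tilde\alpha$. Since $\ell$ does not depend on $r$, we can apply \eqref{neu} to each tight pair. For normalized $\Psi$ this gives
\begin{align*}
\ip\Psi{\HF\Psi}&\ge I-C\int\sum_{\rm tight}e^{-ct}|\Psi|^2-CNe^{-cL},\\
I&=\int\Big(\frac12\sum_{\rm tight,\,loose}|\nabla_X\Psi|^2+E_bN'|\Psi|^2\Big).
\end{align*}

Now fix $r$ with $m\le L/20$, and fix the other fermions. Integrate over $X$ along rays in the Voronoi cells of the latter. On each ray the pair is loose for $5m\le t<10m$ and tight for $t\ge10m$. The Cauchy--Schwarz inequality gives $|f(t)-f(t')|^2\le(5m)^{-1}\int_{5m}|f'|^2t^2dt$ for $t,t'\ge5m$. Hence
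\[
\int_{10m}t^{-4}|f|^2\,t^2dt\le\frac C{m^2}\int_{5m}|f'|^2\,t^2dt+\frac C{m^4}\int_{5m}^{10m}|f|^2\,t^2dt ,
\]
where all integrals stop at the boundary of the cell. Summing over pairs, $\int\sum_{\rm tight}t^{-4}|\Psi|^2\le C\ell_0^{-2}I$. For large $\ell_0$ we conclude that
\[
\HF\ge\sum_{\rm tight}t^{-4}+\tfrac12E_bN'-CNe^{-cL}.
\]
If $N'=0$, some tight pair has $t\le2d$. Assumption~\ref{a2} follows with $\nu=4$.
\end{proof}

\begin{lemma}\label{pairs}
Let $R$ be larger than a suitable constant, and let $L\ge100R$. For a normalized fermionic state $\Psi$ put
\[
\epsilon_R=R^\nu\big(\ip\Psi{\HF\Psi}+NL^{-4}\big)+Ne^{-cR}.
\]
There is a function $F(X,r)$, symmetric in the pairs and supported where $|r_i|\le2R$ and $|X_i-X_j|\ge8R$ for all $i\ne j$, such that $\|F\|\le1$ and $\Phi(X)=\int F\,\alpha^{\otimes N}dr$ satisfies
\[
\|\Psi-\A F\|^2+\|F-\Phi\,\alpha^{\otimes N}\|^2+\|\nabla\Phi\|^2\le C\epsilon_R .
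\]
The same holds on $\R^3$, with $L^{-4}$ replaced by zero.
\end{lemma}

\begin{proof}
Assumption~\ref{a2} passes to $\R^3$ by testing it on compactly supported functions and letting $L\to\infty$. Put $\Psi_1=\bar\theta(d/10R)\Psi$. The IMS localization formula and Assumption~\ref{a2} give
\[
\|\Psi-\Psi_1\|^2+\ip{\Psi_1}{\HF\Psi_1}\le C\epsilon_R .
\]
For a set $M$ of index pairs $(i,j)$ let
\[
\chi_M=\prod_{(i,j)\in M}\theta(|x_i-y_j|/R)\prod_{(i,j)\notin M}\bar\theta(|x_i-y_j|/R),
\]
so that $\sum_M\chi_M^2=1$. On the support of $\Psi_1$, each fermion has at most one other fermion within distance $2R$. Hence only matchings $M$ contribute. On the support of $\chi_M\Psi_1$, only the pairs in $M$ interact, and the localization error is at most
\[
CR^{-2}\Big(N-|M|+\sum_{M}1(|r|\ge R)\Big).
\]
With $P_\alpha=|\alpha\rangle\langle\alpha|$ we have $\kk\ge c(1-P_\alpha)$ and $1(|r|\ge R)\le2(1-P_\alpha)+Ce^{-cR}$. For large $R$ the error is thus absorbed, and
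\begin{equation}\label{ims}
\sum_M\Big\langle\chi_M\Psi_1,\Big[N-|M|+\sum_M(-\Delta_X+1-P_\alpha)\Big]\chi_M\Psi_1\Big\rangle\le C\epsilon_R .
\end{equation}
The $N!$ perfect matchings contribute equally, and on the support of $\Psi_1$ their cutoffs have disjoint supports. Let $F=\sqrt{N!}\,\chi_{\rm id}\Psi_1$. Then $\A F=\sum_{|M|=N}\chi_M\Psi_1$, so that
\[
\|\Psi_1-\A F\|^2\le\sum_{|M|<N}\|\chi_M\Psi_1\|^2 .
\]
All three bounds now follow from \eqref{ims}.
\end{proof}

\section{Sketch of the proof of Theorem~\ref{main}}

We work on the spectral subspace $\V$ of $H$ corresponding to energies at most
\[
\Omega=s^{2\nu+4}L^{-1}.
\]
Since $\Omega\ll1$, it is unlikely that any two bosons are close to each other. We put
\[
\hH=H-\EB_0,\qquad \E(\Phi)=\ip\Phi{(\hH+\Omega^2)\Phi}.
\]
The aim is to bound every error by a small multiple of $\E(\Phi)$.

\subsection{Upper bound}

We construct a map $J$ that replaces each boson by a pair. When two bosons collide, it also replaces $\varphi$ by $\varphi_{\rm F}$. Two simultaneous collisions have probability of order $\Omega^2$, which is the order we want to resolve, so $J$ must treat them correctly. Triple collisions, and three simultaneous collisions, are rare enough to be cut off.

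The residual $\mathcal R=\HF J-JH$ is small because a colliding pair of bosons is almost exactly in the state $\varphi$. We shall show that
\[
\|\mathcal R\Phi\|^2\lesssim\Omega^{1/2}\E(\Phi),\qquad|\ip{J\Phi}{\mathcal R\Phi}|\lesssim\Omega^{1/4}\E(\Phi).
\]
The second estimate and the min-max principle give the upper bound.

\subsection{Lower bound}

Lemma~\ref{pairs} implies that $\HF\gg L^{-1}$ on the orthogonal complement of $J\V$. This complement is coupled to $J\V$ only through $\mathcal R$. The residual lives on collisions, whose probability is controlled by $\HF$ because of Assumption~\ref{a2}. The coupling therefore costs only $\|\mathcal R\Phi\|^2$, up to a power of $s$.

\section{Useful properties of the bosonic eigenfunctions}

Let $H_n$ be the bosonic Hamiltonian for $n$ particles and $E(n)$ its ground state energy. This is also the bottom of its spectrum without the symmetry constraint. Adding a particle in the constant state shows that $0\le E(n+1)-E(n)\le Cn/L^3$. Hence
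\begin{equation}\label{mu}
E(N)\le Cs^2/L,\qquad E(N)-E(N-m)\le\Omega^2\quad(m\le\min(3,N)).
\end{equation}

For $\Omega^2\le\delta\le\Omega$, let $\V_\delta\subset\V$ be the spectral subspace where $\hH\le\delta$. A vector in $\V$ splits into $O(\log L)$ dyadic spectral pieces. For a non-negative quadratic form $\mathcal Q$ we therefore have
\begin{equation}\label{dyadic}
\mathcal Q(\Phi)\lesssim\Omega^{1/2}\delta\|\Phi\|^2\ \text{ on every }\V_\delta\quad\Longrightarrow\quad\mathcal Q\lesssim\Omega^{1/2}\E\ \text{ on }\V .
\end{equation}

For a function $f$ on $\R^3$, let $f_{ij}$ be its periodization evaluated at $X_i-X_j$. Call $f\ge0$ \emph{admissible} if it is radially decreasing and $\|f\|_1+\|f\|_\infty\lesssim1$. This property is preserved by the heat flow. We count collisions with the admissible weight $w(q)=\exp(-\sqrt{1+q^2}/s)$. Writing $e,e',e''$ for pairs of indices, set
\begin{gather*}
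W_1=\sum_ew_e,\qquad W_2=\sum_{e\ne e'}w_ew_{e'},\\
S=\sum_{i,j,k\text{ distinct}}w_{ij}w_{ik}+\sum_{e,e',e''\text{ disjoint}}w_ew_{e'}w_{e''}.
\end{gather*}
Moving each particle by $O(s)$ changes these functions by at most a constant factor. Moreover $|\nabla S|+|\Delta S|\le CS$.

\begin{lemma}\label{coll}
Let $f$ and $\tilde f$ be admissible.
\begin{enumerate}
\item[(i)] For any number of particles, with or without symmetry, $\sum_{i<j}f_{ij}\lesssim H$.
\item[(ii)] For $\Phi\in\V_\delta$, we have $\sum_{i,j,k\text{ \rm distinct}}\ip\Phi{f_{ij}\tilde f_{ik}\Phi}\lesssim\delta^{3/2}\|\Phi\|^2$.
\item[(iii)] For $\Phi\in\V$, we have $\ip\Phi{W_2\Phi}\lesssim\E(\Phi)$ and $\int S\,(|\Phi|^2+|\nabla\Phi|^2)\lesssim\Omega^{1/2}\E(\Phi)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $Q$ be a cube of side $\ell$ and $y\in Q$. The Poincar\'e--Sobolev inequality and $v(0)>0$ give
\begin{equation}\label{cube}
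\int_Q\big(|\nabla u|^2+v(\cdot-y)|u|^2\big)\ge c(1+\ell)^{-3}\int_Q|u|^2 .
\end{equation}
Suppose that a Neumann cube of side $\ell\ge1$ contains $n\ge2$ particles. Divide it into equal subcubes, at least $n/16$ and at most $n/2$ in number. At least $n/2$ particles share their subcube with another one. Applying \eqref{cube} to each of them bounds the energy below by $cn\min(n/\ell^3,1)$. For $n\ge C\ell^3$ the potential energy alone exceeds $cn^2/\ell^3$. The energy is thus at least $cn^2/\ell^3$ in all cases.

Averaging over translations of a grid of such cubes gives $\sum_{i<j}f_{ij}\le C(1+\lambda^3)H$ when $f$ is the indicator of a ball of radius $\lambda$. For $\lambda>L/10$ one uses the single cube $\Lambda$. The layer cake formula now proves (i).

(ii) Single out $m$ particles and let $\Delta'$ be their Laplacian. Since $v\ge0$, the Trotter formula gives $|e^{-tH}\Phi|\le(e^{t\Delta'/2}\otimes e^{-tH_{N-m}})|\Phi|$. Let $F\ge0$ be a function of the $m$ particles and $G\ge0$ a function of the others. Jensen's inequality yields
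\begin{equation}\label{fk}
\int FG\,|e^{-tH}\Phi|^2\le\|G^{1/2}e^{-tH_{N-m}}\|^2\int(e^{t\Delta'/2}F)\,|\Phi|^2 .
\end{equation}
Take $t=1/\delta$ and write $\Phi=e^{-t\hH}\Phi'$, where $\Phi'\in\V_\delta$ and $\|\Phi'\|\le e\|\Phi\|$. Use \eqref{fk} with $m=3$, $G=1$ and $F=f_{ij}\tilde f_{ik}$. The factor $e^{2t(E(N)-E(N-3))}$ is bounded by \eqref{mu}. The heat kernel in $X_k$ is at most $C\delta^{3/2}$, because $\delta\ge L^{-2}$. The sum in (ii) is therefore
\[
\lesssim N\delta^{3/2}\sum_{i<j}\ip{\Phi'}{(e^{t\Delta}f)_{ij}\Phi'}\lesssim N\Omega\,\delta^{3/2}\|\Phi\|^2 ,
\]
and $N\Omega\lesssim1$.

(iii) Let $G_n$ be the sum of $w_{e_1}\cdots w_{e_n}$ over disjoint pairs. We claim that $\|G_n^{1/2}e^{-ntH}\|^2\lesssim t^{-n}$ for $n\le3$. For $n=1$ this follows from (i). For the induction step use \eqref{fk} at time $(n-1)t$, with $F=w_e$ and with $G=G_{n-1}$ in the other variables. Summing over $e$ and applying (i) gives
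\[
\|G_n^{1/2}e^{-ntH}\Phi\|^2\lesssim t^{-(n-1)}\|H^{1/2}e^{-tH}\Phi\|^2\le t^{-n}\|\Phi\|^2 .
\]
With $t=1/\Omega$ we get $\ip\Phi{G_n\Phi}\lesssim\Omega^n\|\Phi\|^2$ on $\V$. Together with (ii) and \eqref{dyadic}, this bounds $\ip\Phi{W_2\Phi}$ and $\ip\Phi{S\Phi}$. Finally,
\[
\tfrac12\int S|\nabla\Phi|^2\le\tfrac14\int(\Delta S)|\Phi|^2+{\rm Re}\ip{S\Phi}{H\Phi},
\]
and $H\Phi\in\V$ with $\E(H\Phi)\le\E(\Phi)$.
\end{proof}

We next describe the wave function during a collision. For $i<j$ write $X_i=Y+q/2$ and $X_j=Y-q/2$, and let $B=\{|q|\le5s\}$. An \emph{$ij$-fiber} is the set of configurations obtained by letting $q$ run through $B$, with $Y$ and the other positions fixed. On each fiber we decompose
\[
\Phi=u_{ij}\,\varphi+\Phi^\perp_{ij},
\]
where $u_{ij}$ is constant on the fiber and $\Phi_{ij}^\perp$ is orthogonal to $\varphi$ in $L^2(B)$. The operator
\[
T=-\tfrac14\Delta_Y+H_{N-2}-E(N-2)\ge0
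\]
acts on the variables that label the fibers. With $V'=\sum_{k\ne i,j}(v_{ik}+v_{jk})$ and $\mu=E(N)-E(N-2)$, we have
\begin{equation}\label{paireq}
(-\Delta_q+v_{ij}+T)\Phi=(\hH+\mu)\Phi-V'\Phi .
\end{equation}
In the following definitions the norms include the integration over all fibers:
\[
\mathcal X(\Phi)=\sum_{i<j}\|\Phi^\perp_{ij}\|^2_{H^1(B)},\qquad\mathcal Y(\Phi)=\sum_{i<j}\|T^{1/2}\Phi\|^2_{L^2(B)}.
\]

\begin{lemma}\label{reg}
On $\V$ we have $\mathcal X+\mathcal Y\lesssim\Omega^{1/2}\E$.
\end{lemma}

\begin{proof}
By \eqref{dyadic} it suffices to consider a normalized $\Phi\in\V_\delta$. Put $\delta'=(\delta\Omega)^{1/2}$ and
\[
m(q)=(1+|q|)^{-3}e^{-\sqrt{\delta'}|q|/3}.
\]
This function is admissible.

\emph{A scalar estimate.} Let $\omega\ge\delta'$, and let $\phi$ and $f$ be bounded functions on $\R^3$ with $(h+\omega)\phi=f$. We claim that
\begin{equation}\label{scalar}
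\|\phi^\perp\|_{H^1(B)}^2+\omega\|\phi\|_{L^2(B)}^2\lesssim I:=\omega^{-1}\int m|f|^2 .
\end{equation}
Let $G_\omega=e^{-\sqrt\omega|q|}/(4\pi|q|)$. Then
\[
\omega\big\|G_\omega*|f|\big\|^2_{L^2(B)}+\|\nabla G_\omega*f\|^2_{L^2(B)}\lesssim I .
\]
For the part of $f$ in $2B$ this is Young's inequality. For the rest it follows from Cauchy--Schwarz: for $q\in B$, the integrals of $G_\omega(q-\cdot)^2/m$ and $|\nabla G_\omega(q-\cdot)|^2/m$ over the complement of $2B$ are at most $C\omega^{-2}$ and $C\omega^{-1}$. Since $v\ge0$, we have $|\phi|\le G_\omega*|f|$. This bounds the second term in \eqref{scalar}.

For the first term write
\[
\phi+G_0*(v\phi)=G_\omega*f+(G_0-G_\omega)*(v\phi),
\]
and note that $|\nabla(G_0-G_\omega)|\le\sqrt\omega/|q|$. By Poincar\'e's inequality, the right side equals $u+\zeta$ on $B$, with a constant $u$ and $\|\zeta\|_{H^1(B)}^2\lesssim I$. As $\varphi+G_0*(v\varphi)=1$, the function $\phi_1=\phi-u\varphi$ solves
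\[
\phi_1+G_0*(v\phi_1)=\zeta\quad\text{on }B .
\]
Testing with $v\phi_1$ gives $\|v^{1/2}\phi_1\|\le\|v^{1/2}\zeta\|$. The equation then gives $\|\phi_1\|^2_{H^1(B)}\lesssim I$, and \eqref{scalar} follows.

\emph{Application.} Regard $\Phi$ as a periodic function of $q\in\R^3$. By \eqref{paireq},
\[
(h+T+\delta')\Phi=f:=(\hH+\mu+\delta')\Phi-V'\Phi-(v_{ij}-v(q))\Phi .
\]
Expanding in eigenfunctions of $T$ and using \eqref{scalar}, we find
\[
\mathcal X(\Phi)+\mathcal Y(\Phi)\lesssim\sum_{i<j}\int m(q)\,\|(T+\delta')^{-1/2}f(q)\|^2\,dq .
\]
The first term of $f$ lies in $\V$ and has norm at most $3\delta'$. By Lemma~\ref{coll}(i) it contributes $\lesssim\Omega\delta'$.

For the second term, Sobolev's inequality on the torus gives $v(\cdot-x)\le C(-\Delta+L^{-3})$. Hence $V'\le C(T+\Omega)$ for each $q$, and
\[
\|(T+\delta')^{-1/2}V'\Phi(q)\|^2\le C\,\frac\Omega{\delta'}\,\ip{\Phi(q)}{V'\Phi(q)}.
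\]
By Lemma~\ref{coll}(ii) this term contributes $\lesssim\Omega\delta^{3/2}/\delta'$.

The third term is supported in $|q|\ge L/2$. It is negligible because $\sqrt{\delta'}L\ge L^{1/4}$. Finally, $\Omega\delta'+\Omega\delta^{3/2}/\delta'\le2\Omega^{1/2}\delta$, since $\delta\ge\Omega^2$.
\end{proof}

\section{Upper bound}

\subsection{Two pairs}

Let $\alpha_s$ be the normalized multiple of $\theta(2|r|/s)\alpha(r)$. With $\xi$ from Lemma~\ref{scat}, define
\[
\Theta(q,r_1,r_2)=\alpha_s(r_1)\alpha_s(r_2)+\frac{\theta(2|z|/s)\,\xi}{\sqrt2\,\varphi(q)},\qquad J_2f=\A(f\Theta)
\]
for even $f(q)$. Since $\A\xi=\sqrt2\,\xi$, the function $J_2\varphi$ is a truncation of $\varphi_{\rm F}$. In particular, $KJ_2\varphi$ is negligible on any region $|z|\le Cs$.

Next put
\[
\D f=K(f\Theta)-\Theta\,hf-f\,(\kk_1+\kk_2)(\alpha_s\otimes\alpha_s).
\]
The last term is negligible, and second derivatives of $f$ cancel between the other two. The function $\D f$ is supported where $|q|,|r_1|,|r_2|\le2s$. By Lemma~\ref{scat},
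\begin{equation}\label{D}
\|\D f\|\lesssim\|f\|_{H^1(B)},\qquad\text{and $\A\D\varphi$ is negligible.}
\end{equation}

The function $\gamma=J_2^*J_2\varphi-\varphi$ is supported in $|q|\le2s$ and satisfies $\|\gamma\|_{H^1}\lesssim1$. For an even function $f=u\varphi+f^\perp$ on $B$ we claim that
\begin{equation}\label{two}
\big|\ip{J_2f}{\A\D f^\perp}+\bar u\,\ip\gamma{hf}\big|\lesssim\|f^\perp\|_{H^1(B)}^2,
\end{equation}
up to a negligible multiple of $\|f\|^2_{H^1(B)}$. The contribution of $J_2f^\perp$ is bounded by \eqref{D}. In the remaining terms we may cut off $f^\perp$ smoothly outside $|q|\le3s$. Then, up to negligible errors,
\[
\ip{J_2\varphi}{\A\D f^\perp}=\ip{KJ_2\varphi}{J_2f^\perp}-\ip{\varphi+\gamma}{hf^\perp}=-\ip\gamma{hf},
\]
because $h\varphi=0$. This proves \eqref{two}.

\subsection{The trial states}

Call $i,j$ \emph{close} if $|X_i-X_j|\le10s$. Let $\mathcal G$ be the set of configurations in which the close pairs are disjoint and at most two in number. Put $\chi=\theta(S/c_0)$. We choose the constant $c_0$ so small that every configuration obtained from the support of $\chi$ by moving each particle at most $10s$ lies in $\mathcal G$. On $\mathcal G$ define
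\begin{equation}\label{defJ}
\bT=\prod_{i<j\text{ close}}\Theta(X_i-X_j,r_i,r_j)\prod_{\text{other }k}\alpha_s(r_k),\qquad J\Phi=\A(\bT\chi\Phi).
\end{equation}
There is no jump when a pair ceases to be close, since $\Theta=\alpha_s\otimes\alpha_s$ for $|q|\ge s$.

Call $F(X,r)$ \emph{sparse} if it is supported where $X\in\mathcal G$ and all $|r_i|\le4s$. For sparse $F$ and $F'$, consider
\begin{equation}\label{perm}
\ip{\A F'}{\A F}=\sum_\pi{\rm sgn}(\pi)\ip{\pi F'}F .
\end{equation}
At a point where $\pi F'$ and $F$ are both nonzero, $|X_i-X_{\pi(i)}|\le8s$ for all $i$. Hence $\pi$ is a product of transpositions of close pairs, and it moves each $X_i$ by at most $4s$. At most four permutations contribute at any point of either support. By Cauchy--Schwarz, $\|\A F\|\le2\|F\|$.

\begin{lemma}\label{lift}
We have $\|J\|\le C$. For $\Phi,\Phi'\in\V$ and $\mathcal R=\HF J-JH$ the following hold.
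\begin{enumerate}
\item[(i)] $|\ip{J\Phi'}{J\Phi}-\ip{\Phi'}\Phi|\lesssim\Omega\|\Phi'\|\|\Phi\|$.
\item[(ii)] $\|\mathcal R\Phi\|^2\lesssim\Omega^{1/2}\E(\Phi)$. Up to a negligible term, $\mathcal R\Phi$ is supported in $\{d\le s^2\}$.
\item[(iii)] $|\ip{J\Phi}{\mathcal R\Phi}|\lesssim\Omega^{1/4}\E(\Phi)$.
\end{enumerate}
\end{lemma}

The norm bound holds because $\int|\bT|^2dr\le C$. Where $W_1$ is below a small constant $c$, we have $\chi=1$ and no pair is close. By \eqref{perm}, $J$ is isometric on functions supported there, and their images are orthogonal to the images of functions supported in $\{W_1\ge c\}$. The left side of (i) is thus at most $C\|W_1^{1/2}\Phi'\|\|W_1^{1/2}\Phi\|$, and (i) follows from Lemma~\ref{coll}(i).

\subsection{The residual (Proof of Lemma~\ref{lift}(ii))}

Pairs that are not close do not interact. For close $i,j$, the part of $\HF$ that involves them is $-\frac14\Delta_Y+K$, and $\Theta$ does not depend on $Y$. Write $\bT^{ij}$ for $\bT$ with the factor belonging to $i,j$ omitted. Up to the negligible terms containing $\kk\alpha_s$,
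\[
\HF(\bT\chi\Phi)-\bT H(\chi\Phi)=\sum_{i<j}\bT^{ij}\,\D_{ij}(\chi\Phi),
\]
where $\D_{ij}$ acts on the $ij$-fibers.

Decompose $\chi\Phi$ on each fiber. Since $\A=\frac12\A(1-\pi_{ij})$ for the transposition $\pi_{ij}$, the multiple of $\varphi$ gives a negligible contribution after antisymmetrization, by \eqref{D}. All functions occurring here are sparse, by the choice of $c_0$. Up to a negligible term we obtain
\begin{equation}\label{res}
\mathcal R\Phi=\A\Big(F_0+\sum_{i<j}F_{ij}\Big),\qquad F_0=\bT\,[H,\chi]\Phi,\qquad F_{ij}=\bT^{ij}\D_{ij}(\chi\Phi)^\perp_{ij}.
\end{equation}

We have $(1-\chi)^2+|\nabla\chi|^2+|\Delta\chi|^2\le CS$. Lemma~\ref{coll}(iii) therefore gives
\begin{equation}\label{F0}
\|F_0\|^2+\|(1-\chi)\Phi\|_{H^1}^2\lesssim\Omega^{1/2}\E(\Phi).
\end{equation}
Only fibers that meet the support of $\chi$ contribute to the $F_{ij}$, and each configuration lies on at most two such fibers. By \eqref{D}, \eqref{F0} and Lemma~\ref{reg},
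\begin{equation}\label{Fij}
\Big\|\sum_{i<j}|F_{ij}|\Big\|^2\lesssim\mathcal X(\Phi)+\|(1-\chi)\Phi\|_{H^1}^2\lesssim\Omega^{1/2}\E(\Phi).
\end{equation}
This proves the norm estimate. On the supports of $F_0$ and $F_{ij}$ we have $W_1\ge c$. Two of the $X_i$ are then within distance $Cs\log L$, so that $d\le s^2$.

\subsection{The energy (Proof of Lemma~\ref{lift}(iii))}

The function $F_0$ is supported in $\{S\ge c_0\}$. By \eqref{perm}, only the values of $\Phi$ on a set $\{S\ge c\}$ enter $\ip{J\Phi}{\A F_0}$. This term is thus $\lesssim\Omega^{1/2}\E(\Phi)$, by \eqref{F0} and Lemma~\ref{coll}(iii).

Call an $ij$-fiber \emph{good} if $\sum_{e\ne\{i,j\}}w_e\le c_1$ at $q=0$, and \emph{bad} otherwise. Choose $c_1$ so small that on a good fiber $\chi=1$ and no other pair is close. On bad fibers $W_2\ge c$. By \eqref{perm}, \eqref{Fij} and Lemma~\ref{coll}(iii), their contribution to $\sum_{i<j}\ip{J\Phi}{\A F_{ij}}$ is
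\begin{equation}\label{bad}
\lesssim\ip\Phi{W_2\Phi}^{1/2}\big(\Omega^{1/2}\E(\Phi)\big)^{1/2}\lesssim\Omega^{1/4}\E(\Phi).
\end{equation}

On a good fiber, only the identity and $\pi_{ij}$ contribute to \eqref{perm}, and the other variables $r_k$ integrate to one. What remains is $\ip{J_2\Phi}{\A\D\Phi^\perp_{ij}}$. By \eqref{two}, we may replace it by $-\bar u_{ij}\ip\gamma{h\Phi}$, with a total error $\lesssim\mathcal X(\Phi)$.

We now extend the integral of this expression to all fibers. Since $|\ip\gamma{h\Phi}|\lesssim\|\Phi^\perp_{ij}\|_{H^1(B)}$, the bad fibers add an error $\lesssim\ip\Phi{W_2\Phi}^{1/2}\mathcal X(\Phi)^{1/2}$, which is bounded as in \eqref{bad}. By \eqref{paireq}, it remains to estimate
\[
\sum_{i<j}\int\bar u_{ij}\,\big\langle\gamma,(\hH+\mu)\Phi-T\Phi-V'\Phi\big\rangle ,
\]
where the integral is over all fibers. By Lemma~\ref{coll}(i) and \eqref{mu}, the first term is
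\begin{equation}\label{first}
\lesssim\Omega\,\|\Phi\|\,\|(\hH+\mu)\Phi\|\lesssim\Omega^{3/2}\|\Phi\|\,\E(\Phi)^{1/2}\le\Omega^{1/2}\E(\Phi).
\end{equation}
The second term is $\lesssim\mathcal Y(\Phi)$, because $T$ commutes with integration over $q$. In the third, $V'$ is at most a constant times the number of other particles within distance $5s$ of $Y$. This number is constant on the fiber, so the term is $\lesssim\ip\Phi{S\Phi}$. Lemmas~\ref{coll} and~\ref{reg} complete the proof of Lemma~\ref{lift}. \qed

\subsection{Conclusion}

We have $(\HF-\EB_0)J=J\hH+\mathcal R$. By Lemma~\ref{lift}(i), replacing $\ip{J\Phi}{J\hH\Phi}$ by $\ip\Phi{\hH\Phi}$ costs $\lesssim\Omega\|\Phi\|\|\hH\Phi\|$, which is bounded as in \eqref{first}. All errors are therefore at most
\[
C_\epsilon L^{-1/4+C\epsilon}\ip\Phi{(\hH+L^{-2})\Phi}.
\]
Put $\tau=L^{-1/5}/10$. For small $\epsilon$, large $L$ and $\Phi\in\V$, we obtain
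\begin{align}
\big|\ip{J\Phi}{(\HF-\EB_0)J\Phi}-\ip\Phi{\hH\Phi}\big|&\le\tau\ip\Phi{(\hH+L^{-2})\Phi},\label{diag}\\
\big|\|J\Phi\|^2-\|\Phi\|^2\big|&\le\tau\|\Phi\|^2.\label{norm}
\end{align}
Let $\lambda_j=\EB_j-\EB_0$. If $\lambda_j\le2/L$, the first $j+1$ eigenfunctions of $H$ lie in $\V$. The min-max principle then gives
\begin{equation}\label{upper}
\EF_j\le\EB_j+3\tau(\lambda_j+L^{-2}).
\end{equation}

\section{Lower bound}

\begin{lemma}[A priori bound]\label{gap}
If $\Xi$ is orthogonal to $J\V$, then $\ip\Xi{\HF\Xi}\ge cs^4L^{-1}\|\Xi\|^2$.
\end{lemma}

\begin{proof}
Let $\|\Xi\|=1$ and apply Lemma~\ref{pairs} with $R=s^2$. On the support of the resulting $\Phi$, all bosons are at least $8s^2$ apart. Hence $J\Phi=\A(\Phi\,\alpha_s^{\otimes N})$ and $\ip\Phi{H\Phi}=\frac12\|\nabla\Phi\|^2\le C\epsilon_R$.

The map $\A$ is isometric on functions with the support property stated in Lemma~\ref{pairs}, and $\alpha^{\otimes N}-\alpha_s^{\otimes N}$ is negligible. Thus $\|\Xi-J\Phi\|\le C\epsilon_R^{1/2}+o(1)$. If $P$ is the projection onto $\V$, then
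\[
1=\ip\Xi{\Xi-JP\Phi}\le\|\Xi-J\Phi\|+C\|(1-P)\Phi\|\le C(\epsilon_R/\Omega)^{1/2}+o(1).
\]
It follows that $\epsilon_R\ge c\Omega$. The definitions of $\epsilon_R$ and $\Omega$ give the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Write a fermionic state of finite energy as $\Psi=J\Phi+\Xi$, with $\Phi\in\V$ and $\Xi\perp J\V$. Since $\hH\Phi\in\V$,
\[
\ip\Xi{(\HF-\EB_0)J\Phi}=\ip\Xi{\mathcal R\Phi}.
\]
Assumption~\ref{a2} and Lemma~\ref{gap} give $\|1(d\le s^2)\Xi\|^2\lesssim\ip\Xi{\HF\Xi}$ and $\|\Xi\|^2\le L\ip\Xi{\HF\Xi}$. By Lemma~\ref{lift}(ii), for small $\epsilon$ and large $L$,
\[
2|\ip\Xi{\mathcal R\Phi}|\le\tfrac14\ip\Xi{\HF\Xi}+\tau\ip\Phi{(\hH+L^{-2})\Phi}.
\]
By \eqref{mu} and Lemma~\ref{gap}, we also have $\ip\Xi{(\frac34\HF-\EB_0)\Xi}\ge4L^{-1}\|\Xi\|^2$. Combining these bounds with \eqref{diag},
\begin{equation}\label{lower}
\ip\Psi{(\HF-\EB_0)\Psi}\ge\big\langle\Phi,\big((1-2\tau)\hH-2\tau L^{-2}\big)\Phi\big\rangle+4L^{-1}\|\Xi\|^2 .
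\end{equation}

Require $\Phi$ to be orthogonal to the first $j$ eigenfunctions of $H$. This restricts $\Psi$ to a subspace of codimension at most $j$. Put $\lambda=\min(\lambda_j,2/L)$. From \eqref{lower}, \eqref{norm} and the min-max principle,
\[
\EF_j-\EB_0\ge\lambda-5\tau(\lambda+L^{-2}).
\]
If $\EF_j\le\EB_0+L^{-1}$, this forces $\lambda_j<2/L$. Under the hypothesis of the theorem we therefore always have $\lambda=\lambda_j$, and \eqref{upper} applies as well. This proves \eqref{comp}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Let $\ell=L/N$, which is fixed. After rescaling to the unit torus, $2L^2H$ becomes
\[
-\sum_i\Delta_i+\sum_{i<j}N^2\tilde v\big(N(X_i-X_j)\big),\qquad\tilde v=2\ell^2v(\ell\,\cdot).
\]
The operator $-\Delta+\frac12\tilde v$ has scattering length $\fa$. For non-negative, radial, compactly supported $\tilde v\in L^3$, Theorem~1.1 of \cite{BBCS} gives the formulas in (i) and (ii) for the eigenvalues of this Hamiltonian, with errors $O(N^{-1/4})$. Statements (i) and (ii) now follow from \eqref{comp}.

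In particular, both Hamiltonians have a gap of order $L^{-2}$. For the ground state $\Psi=J\Phi+\Xi$, the bounds \eqref{upper} and \eqref{lower} give
\[
\ip\Phi{\hH\Phi}+L^{-1}\|\Xi\|^2\le C\tau L^{-2}.
\]
Hence $\|\Psi-J\Phi_0\|^2\le C\tau$ for a suitable phase.

By Cauchy--Schwarz in the singular value decomposition of the pair function, an operator that annihilates a normalized pair has norm at most $\sqrt N$ on our Hilbert space. To compute $\lim\|b\Psi\|^2/N$ we may therefore replace $\alpha$ by $\alpha_s$ in $b$. We may also replace $\Psi$ by $J\Phi'$, where $\Phi'=1(W_1<c)\Phi_0$, since $\|\Phi_0-\Phi'\|\to0$ by Lemma~\ref{coll}(i). In the state $J\Phi'$, two fermions within distance $s$ of each other belong to the same pair. Hence $\|bJ\Phi'\|=\|a_0\Phi'\|$, where $a_0$ annihilates a boson in the constant state. Finally, $\|a_0\Phi_0\|^2/N\to1$ by the theorem on complete condensation in the GP limit \cite[Theorem 5.1]{LSSY}.
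\end{proof}

\appendix
\section{Appendix: Proof of Lemma~\ref{scat}}

Call an operator $Q$ \emph{local} if $e^{c|\cdot|}Qe^{c|\cdot|}$ is bounded in $L^2$ for some $c>0$. Direct computation gives
\begin{equation}\label{inter}
J_0^*J_0=1-Q_0,\qquad KJ_0=-J_0\Delta+Q_1,\qquad Q_1f=\A(V_{12}\,f\,\alpha\otimes\alpha),
\end{equation}
where $Q_0$ is the exchange term. By the decay of $\alpha$, the operators $Q_0$, $\nabla Q_0$ and $Q_1$ are local.

\emph{Coercivity.} On antisymmetric functions,
\begin{equation}\label{coer}
K\ge c(1+|z|)^{-\nu},\qquad K+J_0J_0^*\ge c>0 .
\end{equation}
The first bound is Assumption~\ref{a2} for $N=2$ on $\R^3$, since $d\le C|z|$. For the second, let $\psi$ be normalized with $\ip\psi{K\psi}$ small. Multiply it by a normalized, slowly varying function of the center of mass, and apply Lemma~\ref{pairs} with a large fixed $R$. The product is within distance $1/2$ of $(J_0\otimes1)\Phi$, where $\|\Phi\|\le1$. Hence $\|J_0^*\psi\|\ge1/2$, which proves the second bound.

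We also have, for antisymmetric $\eta\in C_c^\infty$,
\begin{equation}\label{grad}
\|\nabla J_0^*\eta\|^2\le C\ip\eta{K\eta}.
\end{equation}
Indeed, with $f=J_0^*\eta$, \eqref{inter} gives $\|\nabla f\|^2=\ip{J_0f}{K\eta}-\ip{Q_1f}\eta$. It also gives $\ip{J_0f}{KJ_0f}\le C\|\nabla f\|^2$, by Hardy's inequality. By Cauchy--Schwarz and \eqref{coer}, both terms are at most $C\|\nabla f\|\ip\eta{K\eta}^{1/2}$.

\emph{Existence.} Complete the test functions in the norm $\ip\eta{K\eta}^{1/2}$. By \eqref{coer}, the functional $\eta\mapsto\ip{K\psi_0}\eta$ is continuous. The problem \eqref{defa} thus has a unique minimizer $\eta$ in the completion, which is real and rotation invariant. It defines a function in $(1+|z|)^{\nu/2}L^2$, and $J_0^*\eta\in L^6$ by \eqref{grad}. The function $\varphi_{\rm F}=\psi_0+\eta$ satisfies
\[
K\varphi_{\rm F}=0,\qquad\ip{K\psi_0}{\varphi_{\rm F}}=4\pi a .
\]

\emph{Asymptotics.} The function $f=J_0^*\varphi_{\rm F}$ is radial, and $f-1\in L^6$. By \eqref{inter}, $\Delta f=Q_1^*\varphi_{\rm F}$. The right side decays exponentially in $L^2$, and its integral is $\ip{Q_11}{\varphi_{\rm F}}=4\pi a$. By Newton's theorem, $f-\varphi$ decays exponentially.

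For $\xi=\varphi_{\rm F}-J_0\varphi$ we then have
\[
(K+J_0J_0^*)\xi=J_0\Delta\varphi-Q_1\varphi+J_0(f-\varphi+Q_0\varphi),
\]
and the right side lies in $e^{-c|z|}L^2$. Conjugation with $\exp(\pm\kappa\sqrt{1+|z|^2})$ changes $K+J_0J_0^*$ by a relatively bounded term of size $O(\kappa)$. As in \cite{CT}, it follows from \eqref{coer} that this operator is invertible on both spaces $e^{\pm\kappa|z|}L^2$ for small $\kappa$. Since $\xi$ lies in the larger space, it lies in the smaller one. Moreover $K\xi=J_0\Delta\varphi-Q_1\varphi$ decays exponentially pointwise. Interior elliptic estimates give the same for $\xi$ and $\nabla\xi$.

\emph{Positivity of $a$.} Let $\eta$ be a test function, and let $\tilde\alpha$ be $\alpha$ cut off smoothly at distance $L/20$. Apply Assumption~\ref{a2} with $N=2$ to $\A(\tilde\alpha\otimes\tilde\alpha)+\eta$, whose squared norm is $O(L^6)$. Dividing by $L^3$ and letting $L\to\infty$ gives
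\[
\ip{\psi_0+\eta}{K(\psi_0+\eta)}\ge c\,\big\|(1+|z|)^{-\nu/2}(\psi_0+\eta)\big\|^2 .
\]
Along a minimizing sequence we obtain $4\pi a\ge c\|(1+|z|)^{-\nu/2}\varphi_{\rm F}\|^2$. This is positive, because $J_0^*\varphi_{\rm F}$ tends to $1$ at infinity. \qed

\end{document}
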